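\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

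\begin{document}

\title{The sharp isoperimetric inequality for minimal surfaces\\
in Hadamard 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every compact minimal surface $\Sigma$ immersed in a complete,
simply connected $3$-manifold $N$ of nonpositive sectional curvature satisfies
$4\pi\Area(\Sigma)\leq\Length(\partial\Sigma)^2$, with equality only for flat,
totally geodesic round disks. Nothing is assumed about the genus, the number
of boundary components or the stability of $\Sigma$. This is a special case of
a sharp Michael--Simon inequality for arbitrary compact surfaces in $N$.
If $K_N\leq -a^2<0$ and the absolute mean curvature of $\Sigma$ is at most
$h\leq a$, we also obtain the sharp isoperimetric inequality for areas below
$\pi/(2a^2)$; its extremals are totally umbilic disks.
\end{abstract}

\section{Introduction.}

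In 1921, Carleman~\cite{car} showed that the area $A$ and the boundary length
$L$ of a minimal disk in $\R^3$ obey the isoperimetric inequality of the plane,
\begin{equation}\label{iso}
4\pi A\leq L^2 .
\end{equation}
It took a century to remove the topological hypothesis. Li, Schoen and
Yau~\cite{lsy} treated minimal surfaces with two boundary components, and
Brendle~\cite{br1} finally proved~\eqref{iso} for all compact minimal surfaces
in $\R^3$, as part of a theorem on submanifolds of Euclidean space of
codimension at most two. Tsiamis~\cite{tsi} recently extended that theorem to
varifolds.

One expects~\eqref{iso} to persist in a {\em Hadamard manifold}, that is, a
complete, simply connected manifold of nonpositive sectional curvature. A
minimal surface in such a space has nonpositive Gaussian curvature, so for
disks this follows from the theorem of Weil~\cite{weil} and Beckenbach and
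Rad\'o~\cite{bera}. For other topological types the sign of the Gaussian
curvature does not suffice, as a long flat cylinder shows. Choe~\cite{choe},
extending his work with Gulliver~\cite{chg} in hyperbolic space, proved that
$4\pi A+a^2A^2\leq L^2$ when the ambient curvature is at most $-a^2\leq0$ and
the surface has one or two boundary components. For an arbitrary boundary,
\eqref{iso} holds with a smaller constant, for instance by Hoffman and
Spruck~\cite{hs}. The restriction to two boundary components appears again in
the work of Meeks and Ramos~\cite{mr}, who bounded the area of surfaces with
absolute mean curvature at most $a$ in Hadamard $3$-manifolds of curvature at
most $-a^2$, and deduced properness theorems from that bound.

In this paper we prove~\eqref{iso} for every compact minimal surface in every
Hadamard $3$-manifold. Our surfaces are smooth and immersed, with smooth
(possibly empty) boundary, and they need not be connected or orientable. We
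write $\II$ for the vector valued second fundamental form and
$H=\frac12\tr\II$ for the mean curvature vector, so that horospheres in
$\mathbb{H}^3$ have $|H|=1$. The cases of equality are described with the
following terminology.

\begin{definition}{\em
A {\em round disk of curvature $c\leq0$} is a Riemannian surface isometric to a
closed geodesic disk in the complete, simply connected surface of constant
curvature $c$. It is {\em flat} if $c=0$.}
\end{definition}

\begin{theorem}\label{thmIso}
Let $\Sigma$ be a compact minimal surface immersed in a Hadamard
$3$-manifold. Then
$$4\pi\Area(\Sigma)\leq\Length(\partial\Sigma)^2 .$$
Equality holds if and only if $\Sigma$ is a totally geodesic, flat round disk.
\end{theorem}

Theorem~\ref{thmIso} is the case $f=1$, $H=0$ of the next result, which is the
Michael--Simon inequality~\cite{ms,hs} with its optimal constant. For $N=\R^3$
it is due to Brendle~\cite{br1}.

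\begin{theorem}\label{thmMS}
Let $\Sigma$ be a compact surface immersed in a Hadamard $3$-manifold $N$, and
let $f$ be a positive smooth function on $\Sigma$. Then
\begin{equation}\label{MS}
\int_\Sigma\sqrt{|\nabla f|^2+4f^2|H|^2}+\int_{\partial\Sigma}f\ \geq\
2\sqrt{\pi}\,\Big(\int_\Sigma f^2\Big)^{1/2}.
\end{equation}
Equality holds if and only if $f$ is constant and $\Sigma$ is a totally
geodesic, flat round disk.
\end{theorem}

Sharp isoperimetric inequalities for {\em domains} in Hadamard manifolds were
proved by Kleiner~\cite{kl} in dimension three, and this year by Chen, Ghomi
and Wang~\cite{cgw} up to dimension nine and by OpenAI~\cite{oa1} in all
dimensions. Sharp filling inequalities, which control {\em area-minimizing}
submanifolds, are in~\cite{sch,oa2}, and sharp Sobolev inequalities on
submanifolds for the $L^2$ norm of the gradient are in~\cite{cm,oa1,adnr}.
These results do not cover~\eqref{iso} for a minimal surface that fails to
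minimize area. To our knowledge, Theorem~\ref{thmIso} is new in variable
curvature as soon as $\partial\Sigma$ has three components.

Our last theorem concerns the class of surfaces studied in~\cite{mr}. It shows
that, for small areas, negative ambient curvature compensates exactly for mean
curvature.

\begin{theorem}\label{thmH}
Let $N$ be a Hadamard $3$-manifold with sectional curvature $K_N\leq-a^2<0$,
and let $h\in[0,a]$. Let $\Sigma$ be a compact surface immersed in $N$ with
$|H|\leq h$ and $\Area(\Sigma)<\pi/(2a^2)$. Then
\begin{equation}\label{isoH}
4\pi\Area(\Sigma)+(a^2-h^2)\Area(\Sigma)^2\leq\Length(\partial\Sigma)^2 .
\end{equation}
Equality holds if and only if $\Sigma$ is a totally umbilic round disk of
curvature $h^2-a^2$ with $|H|=h$.
\end{theorem}

In hyperbolic space, equality in~\eqref{isoH} is attained by disks in totally
geodesic planes, in equidistant surfaces and, when $h=a$, in horospheres.
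Proposition~\ref{propEx} shows that for $h=a$ some bound on the area is
necessary. For $h=0$ our argument does not decide whether the bound can be
dropped.

The proofs follow the Alexandrov--Bakelman--Pucci scheme of Cabr\'e~\cite{cab}
and Brendle~\cite{br1}: one solves a Neumann problem on $\Sigma$ and measures
the set of linear functions that touch the solution from below. A Hadamard
manifold has no linear functions in general, and the Riemannian version of the
method~\cite{br2} needs a {\em lower} curvature bound. We use instead the
largest geodesically convex $1$-Lipschitz function on $N$ that lies below the
solution. Its Monge--Amp\`ere measure is bounded from below by a Gauss--Bonnet
formula, whose only curvature term is the Einstein tensor of $N$ contracted
with the Hessian. In dimension three this term has the right sign. The model
for this argument is Kleiner's use of the Gauss--Bonnet theorem on convex
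hulls~\cite{kl}; see also Ghomi and Spruck~\cite{gs} and Ghomi~\cite{gh} for
related estimates of the total curvature of convex hypersurfaces.

Section~\ref{secGB} contains the Gauss--Bonnet formula. In
Section~\ref{secContact} we use it to prove an estimate for contact sets on
surfaces, which is the main step. Theorem~\ref{thmMS} is deduced in
Section~\ref{secMS} and Theorem~\ref{thmH} in Section~\ref{secH}. The Appendix
contains a lemma used in the cases of equality.

\section{A Gauss--Bonnet formula in Hadamard manifolds.}\label{secGB}

From now on $N$ is a Hadamard $3$-manifold with connection $\nb$, and $r$ is
the distance to a fixed point $o\in N$. We write $\grad$ for the gradient in
$N$ and keep $\nabla$ for surfaces. Let
$G=\Ric-\frac12\mathrm{Scal}\cdot I$ be the Einstein tensor, regarded as a
self-adjoint endomorphism. It is divergence free, and for a unit vector $e$ the
number $-\ip{Ge,e}$ is the sectional curvature of the plane $e^\perp$. Hence
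\begin{equation}\label{Gpos}
K_N\leq-a^2\quad\Longrightarrow\quad G\geq a^2I .
\end{equation}

The integrand in the next proposition is the pull-back of a Thom form of $TN$,
as in the work of Chern~\cite{ch} and Mathai and Quillen~\cite{mq}. We give a
direct proof.

\begin{proposition}\label{propGB}
Let $t\in(0,1)$, let $g\colon[0,\infty)\to[0,\infty)$ be a smooth function that
vanishes on $[t^2,\infty)$, and let $\wh g(s)=\int_s^\infty g$. Let $X$ be a
locally Lipschitz vector field on $N$ with $\ip{X,\grad r}>t$ outside a compact
set, and let $S=\nb X$. Then
\begin{equation}\label{GB}
\int_N\Big(g(|X|^2)\det S-\tfrac12\,\wh g(|X|^2)\tr(GS)\Big)
=\int_{\R^3}g(|p|^2)\,dp .
\end{equation}
\end{proposition}

\begin{proof}
The integrand vanishes where $|X|\geq t$. Interpolating between $X$ and
$\grad r$ far from $o$ preserves the inequality $\ip{X,\grad r}>t$, so we may
assume that $X=\grad r$ outside a ball. We can then approximate $X$, uniformly
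and in $W^{1,3}$, by smooth fields that equal $\grad r$ outside a fixed ball.
Thus we may also assume that $X$ is smooth.

Define smooth functions on $[0,\infty)$ by
$$F(s)=\int_0^1g(\theta^2s)\,\theta^2\,d\theta,\qquad
B(s)=-sF(s)-\tfrac12\wh g(s).$$
They satisfy
\begin{equation}\label{FB}
3F+2sF'=g,\qquad 2B'=F,\qquad
F(1)=-B(1)=c:=\frac1{4\pi}\int_{\R^3}g(|p|^2)\,dp .
\end{equation}
In a local orthonormal frame write $S_{jm}=\ip{\nb_{e_j}X,e_m}$, and let
$T_{il}=\frac12\epsilon_{ijk}\epsilon_{lmn}S_{jm}S_{kn}$ be the cofactor
matrix. Repeated indices are summed.

\begin{claim}\label{claimDiv}
With $s=|X|^2$, the divergence of the vector field
$Z=\big(F(s)T_{il}+B(s)G_{il}\big)X_l\,e_i$ is the integrand on the left
of~\eqref{GB}.
\end{claim}

Assume the claim, and consider a large geodesic sphere centered at $o$, with
principal curvatures $k_1,k_2$. There $X=\grad r$, so~\eqref{FB} gives
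$$\ip{Z,\grad r}=c\,\big(k_1k_2-\ip{G\grad r,\grad r}\big).$$
By the Gauss equation this is $c$ times the Gaussian curvature of the sphere.
The flux of $Z$ is therefore $4\pi c$, and~\eqref{GB} follows from the
divergence theorem.

\begin{proof}[Proof of Claim~\ref{claimDiv}]
With the convention $R(Y,W)=[\nb_Y,\nb_W]-\nb_{[Y,W]}$, the curvature tensor of
a $3$-manifold is
$\ip{R(e_i,e_j)e_q,e_m}=\epsilon_{ijk}\epsilon_{qmp}G_{kp}$. The Ricci identity
then reads $\epsilon_{ijk}\nb_i\nb_jX_m=\epsilon_{qmp}X_qG_{kp}$, and so
$$\nb_iT_{il}=\epsilon_{ijk}\epsilon_{lmn}(\nb_i\nb_jX_m)S_{kn}
=\epsilon_{lmn}\epsilon_{qmp}X_qG_{kp}S_{kn}
=\tr(GS)\,X_l-G_{kl}S_{kn}X_n .$$
Let $\gamma=G_{kl}X_lS_{kn}X_n$. Using $T_{il}S_{in}=\delta_{ln}\det S$,
$\nb_ks=2S_{kn}X_n$ and $\dv G=0$, we find
\begin{align*}
\nb_i(FT_{il}X_l)&=(3F+2sF')\det S+F\big(s\tr(GS)-\gamma\big),\\
\nb_i(BG_{il}X_l)&=B\tr(GS)+2B'\gamma .
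\end{align*}
By~\eqref{FB} the terms in $\gamma$ cancel in the sum, which equals
$g\det S+(sF+B)\tr(GS)$. Since $sF+B=-\frac12\wh g$, the claim follows.
\end{proof}
This completes the proof of the proposition.
\end{proof}

For the gradient of a convex function, the curvature term in~\eqref{GB} has a
sign. We record this together with an elementary bound that we will also need.
Here $\sigma_2(S)$ is the second elementary symmetric function of the
eigenvalues of $S$.

\begin{corollary}\label{corConvex}
Suppose $K_N\leq-a^2\leq0$. Let $X$ be the gradient of a convex
$C^{1,1}_{\rm loc}$ function on $N$, and let $S=\nb X$.
\begin{enumerate}[1.]
\item\label{c1} If $t$, $g$ and $X$ are as in Proposition~\ref{propGB}, then
$$\int_{\R^3}g(|p|^2)\,dp\leq
\int_N\Big(g(|X|^2)\det S-\frac{a^2}2\,\wh g(|X|^2)\tr S\Big).$$
\item\label{c2} If $|X|\leq1$ and $Q\subset N$ is compact, then
$\int_Q\sigma_2(S)$ is bounded by a constant that depends only on $N$ and $Q$.
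\end{enumerate}
\end{corollary}

\begin{proof}
Almost everywhere $S$ is symmetric and nonnegative, so $\tr(GS)\geq a^2\tr S$
by~\eqref{Gpos}. This proves item~\ref{c1}.

For item~\ref{c2}, choose nonnegative smooth functions $\chi,\chi_1$ with
compact support such that $\chi=1$ on $Q$ and $\chi_1\geq|\grad\chi|$. The
identity
$$\dv\big((\tr S)X-SX\big)=2\sigma_2(S)-\Ric(X,X)$$
holds for smooth fields, and by approximation it holds weakly for Lipschitz
fields. Since $\Ric\leq0$ and $|(\tr S)X-SX|\leq\tr S$, it gives
$$2\int_N\chi\,\sigma_2(S)\leq\int_N\chi_1\tr S
=-\int_N\ip{\grad\chi_1,X}\leq\int_N|\grad\chi_1| .\qedhere$$
\end{proof}

\section{An estimate for contact sets on surfaces.}\label{secContact}

Let $\varphi\colon\Sigma\to N$ be an isometric immersion of a compact surface,
with outward conormal $\nu$ along $\partial\Sigma$. We denote points of the
normal bundle by $(x,y)$, where $y$ is a normal vector at $x\in\Sigma$, and we
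give this bundle the product measure $dy\,dA$. For $u\in C^2(\Sigma)$, let
$$s(x,y)=|\nabla u(x)|^2+|y|^2,\qquad
M(x,y)=\Hess_\Sigma u(x)-\ip{\II_x,y},$$
$$\Omega=\{(x,y)\mid s(x,y)<1\},\qquad
\cA=\{(x,y)\in\Omega\mid M(x,y)\geq0\}.$$
We will use several times that, if $|\nabla u(x)|<1$, then
\begin{equation}\label{arch}
\int_{\{y\,\mid\,(x,y)\in\Omega\}}\frac{dy}{\sqrt{1-s}}=\pi .
\end{equation}
Let $\B^3$ be the unit ball of $\R^3$, and let $[\,\cdot\,]_+$ denote the
positive part.

\begin{theorem}\label{thmContact}
Suppose $K_N\leq-a^2\leq0$, and let $u\in C^2(\Sigma)$ satisfy
$\ip{\nabla u,\nu}\geq1$ on $\partial\Sigma$. Let $g$ be a smooth function on
$[0,1)$ with $0\leq g(s)\leq C(1-s)^{-1/2}$ for some $C$, and let
$\wh g(s)=\int_s^1g$. Then
\begin{equation}\label{contact}
\int_{\B^3}g(|p|^2)\,dp\ \leq\
\int_{\cA}\Big[g(s)\det M-\frac{a^2}2\,\wh g(s)\Big]_+dy\,dA .
\end{equation}
\end{theorem}

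\begin{proof}
By~\eqref{arch} and dominated convergence, we may multiply $g$ by a cut-off
function and assume that $g$ vanishes on $[t^2,\infty)$ for some $t<1$.

Define the convex envelope
$$U=\sup\{\psi\mid\psi\colon N\to\R\text{ is convex and $1$-Lipschitz, and }
\psi\circ\varphi\leq u\}.$$
Every competitor satisfies $\psi\leq u(x)+d(\varphi(x),\cdot)$ for
$x\in\Sigma$, and $r-C_1$ is a competitor for a large constant $C_1$. Hence $U$
is finite, convex and $1$-Lipschitz, $U\circ\varphi\leq u$ and $U\geq r-C_1$.

As $U$ need not be differentiable, we pass to its Moreau regularization, which
plays the role of the parallel surfaces in~\cite{kl}. For $\ve\in(0,1)$, let
\begin{equation}\label{moreau}
U_\ve(w)=\min_{z\in N}\Big(U(z)+\frac{d(z,w)^2}{2\ve}\Big).
\end{equation}
Since $U$ is $1$-Lipschitz, $U-\ve/2\leq U_\ve\leq U$ and any minimizer $z$
satisfies $d(z,w)\leq\ve$. The function being minimized is convex on
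$N\times N$, so $U_\ve$ is convex. Moreover, $U_\ve$ is touched from above at
$w$ by the smooth function $U(z)+d(z,\cdot)^2/(2\ve)$. In local coordinates
$U_\ve$ is thus both semiconvex and semiconcave, which implies that it is
$C^{1,1}_{\rm loc}$; see~\cite[Section~3.3]{cs}. Let $X=\grad U_\ve$ and
$S=\nb X$. The upper support function also shows that, if $z$ is a minimizer
in~\eqref{moreau} and $w=\exp_z(\ve p)$, then
\begin{equation}\label{gradU}
X(w)=\frac{d}{d\theta}\Big|_{\theta=\ve}\exp_z(\theta p),\qquad
|X(w)|=|p|\leq1 .
\end{equation}

By convexity along geodesics issuing from $o$,
$$\ip{X,\grad r}\geq\frac{U_\ve-U_\ve(o)}{r}\geq1-\frac{C_1+1+U(o)}{r}.$$
Thus $\ip{X,\grad r}>t$ outside a closed ball $Q$ that does not depend on
$\ve$. Let $D\subset Q$ be the set of points where $X$ is differentiable and
$|X|<t$. By item~\ref{c1} of Corollary~\ref{corConvex},
\begin{equation}\label{lower}
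\int_{\B^3}g(|p|^2)\,dp\leq\int_D\Theta,\qquad\text{where}\quad
\Theta=g(|X|^2)\det S-\frac{a^2}2\,\wh g(|X|^2)\tr S .
\end{equation}

On the normal bundle of $\Sigma$, define the $C^1$ maps
$$P(x,y)=d\varphi(\nabla u(x))+y,\qquad
\Phi=\exp(\ve P),\qquad
V=\frac{d}{d\theta}\Big|_{\theta=\ve}\exp(\theta P).$$
The next claim says that $S$ is almost degenerate, except at points that come
from $\cA$.

\begin{claim}\label{claimContact}
There is a constant $C_0$ such that the following holds for all small $\ve$. If
$w\in D$ and every eigenvalue of $S(w)$ is greater than $C_0\ve$, then there
exists $(x,y)\in\cA$ with $\Phi(x,y)=w$ and $V(x,y)=X(w)$.
\end{claim}

We first show how the claim implies the theorem. Let $W\subset D$ be the set of
points where all eigenvalues of $S$ exceed $C_0\ve$. On $D\setminus W$ we have
$\det S\leq C_0\ve\,\sigma_2(S)$, so item~\ref{c2} of
Corollary~\ref{corConvex} gives
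\begin{equation}\label{degenerate}
\int_{D\setminus W}\Theta\leq O(\ve).
\end{equation}
Consider the Borel set
$$\cA_\ve=\{(x,y)\in\cA\mid\Phi(x,y)\in W,\ X(\Phi(x,y))=V(x,y)\}.$$
By the claim $\Phi(\cA_\ve)=W$, and the area formula yields
\begin{equation}\label{area}
\int_W\Theta\leq\int_{\cA_\ve}[\Theta\circ\Phi]_+\,|\det d\Phi|\,dy\,dA .
\end{equation}
The fields $X\circ\Phi$ and $V$ agree on $\cA_\ve$, and both are differentiable
at each point of this set. At its density points, hence almost everywhere on
it,
\begin{equation}\label{chain}
S\circ d\Phi=\nb V .
\end{equation}

To evaluate~\eqref{chain}, take a local orthonormal frame $e_1,e_2$ of $\Sigma$
and a local unit normal $n$. Lift $e_1,e_2$ horizontally to the normal bundle,
and let $\partial_y$ be the unit vertical vector corresponding to $n$. Then
$$\nb_{e_i}P=\sum_jM_{ij}e_j+\II(e_i,\nabla u),\qquad\nb_{\partial_y}P=n,$$
and so $|\det\nb P|=|\det M|$. For $\zeta\in\{e_1,e_2,\partial_y\}$ we have
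$d\Phi(\zeta)=J(\ve)$ and $\nb_\zeta V=J'(\ve)$, where $J$ is the Jacobi field
along $\theta\mapsto\exp(\theta P)$ with $J'(0)=\nb_\zeta P$ and with $J(0)$
equal to $e_1$, $e_2$ or $0$, respectively. In a parallel frame, and uniformly
on $\Omega$, this gives
$$d\Phi(e_i)=e_i+O(\ve),\qquad d\Phi(\partial_y)=\ve n+O(\ve^2),\qquad
\nb V=\nb P+O(\ve).$$
In particular, $|\det d\Phi|=\ve+O(\ve^2)$. Since $S\geq0$, it follows
from~\eqref{chain} that, almost everywhere on $\cA_\ve$,
\begin{align*}
\det S\,|\det d\Phi|&=|\det\nb V|=\det M+O(\ve),\\
\tr S\,|\det d\Phi|&\geq
\frac{|\nb_{\partial_y}V|}{|d\Phi(\partial_y)|}\,|\det d\Phi|=1+O(\ve).
\end{align*}
Also $|X\circ\Phi|^2=|P|^2=s$ on $\cA_\ve$. Hence the right hand side
of~\eqref{area} is at most the right hand side of~\eqref{contact} plus
$O(\ve)$. Combining this with~\eqref{lower} and~\eqref{degenerate}, and letting
$\ve\to0$, we obtain~\eqref{contact}.

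\begin{proof}[Proof of Claim~\ref{claimContact}]
Let $w\in D$, let $\lambda$ be the least eigenvalue of $S(w)$, and assume
$\lambda>\ve$. Let $z$ be a minimizer in~\eqref{moreau} and write
$w=\exp_z(\ve p)$, so that $|p|<t$ by~\eqref{gradU}. We proceed in three steps.

\smallskip
{\em Step 1. If $\lambda>C_0\ve$, there is a smooth function $\eta\leq U$,
defined near $z$, with $\eta(z)=U(z)$, $\grad\eta(z)=p$ and $\Hess\eta(z)>0$.}

Since $X$ is differentiable at $w$, the function $U_\ve$ has a second order
Taylor expansion there. Hence there is a smooth function $q\leq U_\ve$ near $w$
with $q(w)=U_\ve(w)$, $\grad q(w)=X(w)$ and $\Hess q(w)=S(w)-\ve I$. Extend $p$
to a vector field $Y$ by parallel transport along the geodesics issuing from
$z$, and let
$$E(z')=\exp_{z'}(\ve Y(z')),\qquad\eta=q\circ E-\frac\ve2|p|^2 .$$
We have $E(z)=w$ and $d(z',E(z'))=\ve|p|$ for all $z'$. By~\eqref{moreau},
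$\eta\leq U$ near $z$, with equality at $z$.

Given a unit vector $\xi\in T_zN$, let $\gamma(\tau)=\exp_z(\tau\xi)$ and
$\beta=E\circ\gamma$. Then $\beta'(0)=J(\ve)$, where $J$ is the Jacobi field
along $\theta\mapsto\exp_z(\theta p)$ with $J(0)=\xi$ and $J'(0)=0$. The inner
product of $J$ with the velocity of this geodesic is constant, so
by~\eqref{gradU},
$$(\eta\circ\gamma)'(0)=\ip{X(w),J(\ve)}=\ip{p,\xi}.$$
The curve $\beta$ depends smoothly on $(\ve,z,p,\xi)$, these parameters range
over a fixed compact set, and $\beta$ is a unit speed geodesic when $\ve=0$.
Therefore $|\beta'(0)|^2\geq\frac12$ for small $\ve$, and
$|\nb_{\beta'}\beta'(0)|\leq C_2\ve$ with $C_2$ depending only on $N$ and $Q$.
It follows that
$$(\eta\circ\gamma)''(0)=\Hess q(\beta',\beta')+\ip{X(w),\nb_{\beta'}\beta'}
\geq\tfrac12(\lambda-\ve)-C_2\ve .$$
This proves Step~1 with $C_0=1+2C_2$.

\smallskip
{\em Step 2. There is $x\in\Sigma$ with $\varphi(x)=z$ and $u(x)=U(z)$.}

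This is the usual perturbation argument for convex envelopes;
compare~\cite{ob}. If there is no such $x$, the compactness of $\Sigma$
provides $\rho,\delta>0$ such that $u\geq U\circ\varphi+\delta$ on the preimage
of the closed ball $\overline B$ of radius $\rho$ centered at $z$. After
decreasing $\rho$, we may assume that $\eta\leq U$, $\Hess\eta>0$ and
$|\grad\eta|<1$ on $\overline B$. For small $b>0$, the function
$$\widetilde\eta=\eta+b\big(\tfrac12\rho^2-d(z,\cdot)^2\big)$$
is convex and $1$-Lipschitz on $\overline B$, is at most $U+\delta$ there, and
is less than $U$ near $\partial\overline B$. Let $\psi$ equal
$\max(U,\widetilde\eta)$ on $\overline B$ and $U$ elsewhere. Then $\psi$ is
convex and $1$-Lipschitz locally, hence globally, and $\psi\circ\varphi\leq u$.
But $\psi(z)>U(z)$, contrary to the definition of $U$.

\smallskip
{\em Step 3. Conclusion.}

Near $x$ we have $\eta\circ\varphi\leq U\circ\varphi\leq u$, with equality at
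$x$, so $u-\eta\circ\varphi$ has a local minimum at $x$. If $x$ were in
$\partial\Sigma$, we would obtain
$1\leq\ip{\nabla u,\nu}\leq\ip{p,d\varphi(\nu)}<1$. Thus $x$ is an interior
point. The first derivative test shows that $p=P(x,y)$ for a normal vector $y$,
and the second derivative test gives
$$0\leq\Hess_\Sigma(u-\eta\circ\varphi)(x)=M(x,y)-\Hess\eta(z)|_{T_x\Sigma}.$$
Hence $(x,y)\in\cA$. Finally, $\Phi(x,y)=\exp_z(\ve p)=w$, and $V(x,y)=X(w)$
by~\eqref{gradU}.
\end{proof}
The proof of Theorem~\ref{thmContact} is complete.
\end{proof}

\section{The proof of Theorem~\ref{thmMS}.}\label{secMS}

With Theorem~\ref{thmContact} available, we can use the Neumann problem and the
pointwise estimate of Brendle~\cite{br1}.

We first observe that if $K_N\leq-a^2\leq0$, then no closed surface in $N$
satisfies $|H|\leq a$. Indeed, at a point farthest from $o$ the surface touches
a geodesic sphere from inside, and the principal curvatures of that sphere are
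greater than $a$. In particular, the left hand side of~\eqref{MS} is positive.
Since the square root is strictly subadditive, it suffices to prove the theorem
for connected $\Sigma$.

Let $\omega=\sqrt{|\nabla f|^2+4f^2|H|^2}$. After multiplying $f$ by a
constant, we may assume that
\begin{equation}\label{normal}
\int_\Sigma\omega+\int_{\partial\Sigma}f=2\int_\Sigma f^2 ,
\end{equation}
and then~\eqref{MS} is equivalent to $\int_\Sigma f^2\geq\pi$.
Equation~\eqref{normal} is the compatibility condition for the problem
$$\dv(f\nabla u)=2f^2-\omega\quad\text{in }\Sigma,\qquad
\ip{\nabla u,\nu}=1\quad\text{on }\partial\Sigma .$$
As $\omega$ is Lipschitz, this problem has a solution
$u\in C^{2,\alpha}(\Sigma)$. On $\Omega$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{trace}
f\tr M=2f^2-\omega-\ip{\nabla f,\nabla u}-2f\ip{H,y}
\leq2f^2-(1-\sqrt s)\,\omega .
\end{equation}
Thus $\det M\leq(\frac12\tr M)^2\leq f^2$ on $\cA$.

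We apply Theorem~\ref{thmContact} with $a=0$ and $g(s)=(1-s)^{-1/2}$, whose
integral over $\B^3$ is $\pi^2$. By~\eqref{arch},
\begin{equation}\label{finalMS}
\pi^2\leq\int_{\cA}\frac{\det M}{\sqrt{1-s}}
\leq\int_\Omega\frac{f^2}{\sqrt{1-s}}
=\pi\int_{\{|\nabla u|<1\}}f^2\leq\pi\int_\Sigma f^2 .
\end{equation}
This proves~\eqref{MS}.

Suppose that equality holds in~\eqref{MS}, and hence throughout
\eqref{finalMS}. Then $\{|\nabla u|<1\}$ is dense in $\Sigma$, and $M\geq0$ and
$\det M=f^2$ almost everywhere in $\Omega$, hence everywhere in $\Omega$.
By~\eqref{trace}, this forces $\omega=0$ and $M=fI$ on $\Omega$. Therefore $f$
is constant, and since $M$ does not depend on $y$, we have $\II=0$ and
$\Hess_\Sigma u=fI$ on $\Sigma$. Also $|\nabla u|\leq1$, and $\partial\Sigma$
is not empty because $H=0$. Lemma~\ref{lemmaDisk}, with $k=0$ and $\lambda=f$,
shows that $\Sigma$ is a flat round disk. Conversely, a totally geodesic, flat
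round disk with $f$ constant gives equality. This proves Theorem~\ref{thmMS},
and with it Theorem~\ref{thmIso}.\qed

\section{Proof of Theorem~\ref{thmH}.}\label{secH}

In this section we keep the curvature term in~\eqref{contact} and use it to
absorb the mean curvature. Write $A=\Area(\Sigma)$,
$L=\Length(\partial\Sigma)$ and
$$k=a^2-h^2\geq0,\qquad\lambda_0=\sqrt{a^2+h^2}.$$
The function $A\mapsto\sqrt{4\pi A+kA^2}$ is strictly concave and vanishes at
$0$, so it is strictly subadditive and we may assume that $\Sigma$ is
connected. By the observation at the start of Section~\ref{secMS}, $L>0$.

\subsection{A nonlinear Neumann problem.}

For $\lambda\geq\lambda_0$ and $v\in C^1(\Sigma)$, let
$$\kappa_\lambda[v]=\sqrt{\lambda^2+k\min(|\nabla v|^2,1)} .$$

\begin{claim}\label{claimPDE}
There exist $\lambda\geq\lambda_0$, $\tau\geq1$ and
$u\in C^{2,\alpha}(\Sigma)$ such that
$$\Delta_\Sigma u=2\kappa_\lambda[u]\quad\text{in }\Sigma,\qquad
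\ip{\nabla u,\nu}=\tau\quad\text{on }\partial\Sigma,$$
and such that $\tau=1$ or $\lambda=\lambda_0$.
\end{claim}

\begin{proof}
For $v\in C^1(\Sigma)$, the function
$\lambda\mapsto2\int_\Sigma\kappa_\lambda[v]$ is continuous, strictly
increasing and at least $2\lambda A$. Let $\lambda(v)$ be the least
$\lambda\geq\lambda_0$ at which its value is at least $L$, and let $\tau(v)L$
be that value. Then $\lambda(v)$ and $\tau(v)$ are bounded continuous functions
of $v$, we have $\tau(v)\geq1$, and $\tau(v)=1$ unless $\lambda(v)=\lambda_0$.

Let $\mathcal T(v)$ be the solution with zero mean of the linear Neumann
problem with right hand side $2\kappa_{\lambda(v)}[v]$ and boundary value
$\tau(v)$; the definition of $\tau(v)$ is its compatibility condition. By the
$W^{2,p}$ estimates with $p>2$, the map $\mathcal T$ is continuous from
$C^1(\Sigma)$ to itself, and its image is bounded in $C^{1,\alpha}(\Sigma)$.
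Schauder's fixed point theorem gives $u=\mathcal T(u)$. The right hand side is
then H\"older continuous, so $u\in C^{2,\alpha}(\Sigma)$.
\end{proof}

\subsection{The inequality and the case of equality.}

Fix $\lambda$, $\tau$ and $u$ as in Claim~\ref{claimPDE}, and write
$\kappa=\kappa_\lambda[u]$ and $\mu=\sqrt{\lambda^2+k}$, so that
$\lambda\leq\kappa\leq\mu$.

\begin{claim}\label{claimEst}
$\displaystyle\int_{\{|\nabla u|<1\}}(2\kappa-\mu)\geq\frac{2\pi}{\mu+\lambda}$.
\end{claim}

\begin{proof}
We apply Theorem~\ref{thmContact} with
$$g(s)=\frac{\mu}{\pi(\lambda^2+ks)\sqrt{1-s}} .$$
Since $k\geq0$, we have $\wh g(s)\leq2(1-s)g(s)$. Fix $x$ with
$|\nabla u(x)|<1$, and integrate over the fiber of $\Omega$ above $x$, where
$\lambda^2+ks=\kappa^2+k|y|^2$. Regarding $y$ as a real variable and
substituting $y=\sqrt{1-|\nabla u|^2}\,\sin\theta$, we find
\begin{equation}\label{fibers}
\int g\,dy=\frac1\kappa,\qquad
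k\int|y|^2g\,dy=\mu-\kappa,\qquad
\int\wh g\,dy=2\int|y|^2g\,dy .
\end{equation}
Here the second identity follows from the first one and~\eqref{arch}, and the
third is an integration by parts. The computation behind the first identity
also gives
$$\int_{\B^3}g(|p|^2)\,dp=\pi\int_0^1\frac{d\sigma}{\sqrt{\lambda^2+k\sigma}}
=\frac{2\pi}{\mu+\lambda}.$$

We have $\tr M=2(\kappa-\ip{H,y})$. Thus
$g\det M-\frac{a^2}2\wh g\leq\Lambda$, where
$$\Lambda=g(s)\big(\kappa-\ip{H,y}\big)^2-\frac{a^2}2\,\wh g(s).$$
Since $|y|^2+(1-s)\leq1$ on $\Omega$, the Cauchy--Schwarz inequality gives
$h|y|+a\sqrt{1-s}\leq\lambda_0\leq\kappa$. Therefore
\begin{equation}\label{positive}
\Lambda\geq g(s)\Big(\big(\kappa-h|y|\big)^2-a^2(1-s)\Big)\geq0
\quad\text{on }\Omega,
\end{equation}
and $\Lambda>0$ on $\Omega$ if $\lambda>\lambda_0$. It follows that the right
hand side of~\eqref{contact} is at most $\int_\Omega\Lambda$. The term of
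$\Lambda$ that is odd in $y$ integrates to zero on each fiber, so
by~\eqref{fibers},
\begin{equation}\label{fiberL}
\int\Lambda\,dy=\kappa+(|H|^2-a^2)\int|y|^2g\,dy
\leq\kappa-k\int|y|^2g\,dy=2\kappa-\mu .
\end{equation}
This proves the claim.
\end{proof}

If $\lambda=\lambda_0$, then $\mu^2=2a^2$. As $2\kappa-\mu\leq\mu$ and
$\mu+\lambda\leq2\mu$, Claim~\ref{claimEst} would give
$A\geq\pi/\mu^2=\pi/(2a^2)$, contrary to our hypothesis. Hence
$\lambda>\lambda_0$ and $\tau=1$.

On the set $\{|\nabla u|\geq1\}$ we have $2\kappa-\mu=\mu>0$. The divergence
theorem and Claim~\ref{claimEst} now give
$$L=\int_\Sigma2\kappa=\mu A+\int_\Sigma(2\kappa-\mu)
\geq\mu A+\frac{2\pi}{\mu+\lambda}.$$
Let $m=\mu+\lambda$. Since $\mu^2-\lambda^2=k$, we have $2\mu=m+k/m$, and so
$$L\geq\frac{mA}2+\frac{4\pi+kA}{2m}\geq\sqrt{4\pi A+kA^2},$$
which is~\eqref{isoH}.

Suppose that equality holds. Then $\{|\nabla u|\geq1\}$ has measure zero, and
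all the estimates in the proof of Claim~\ref{claimEst} are equalities almost
everywhere. Since $\Lambda>0$, we obtain $\det M=(\frac12\tr M)^2$ on $\Omega$,
that is, $M=(\kappa-\ip{H,y})I$. Thus $\Hess_\Sigma u=\kappa I$ and $\Sigma$ is
totally umbilic, and equality in~\eqref{fiberL} gives $|H|=h$. As
$|\nabla u|\leq1$, Lemma~\ref{lemmaDisk} shows that $\Sigma$ is a round disk of
curvature $-k=h^2-a^2$. Conversely, every such disk satisfies
$L^2=4\pi A+kA^2$. This proves Theorem~\ref{thmH}.\qed

\subsection{Some remarks on Theorem~\ref{thmH}.}

The catenoid cousins of Bryant~\cite{bry} show that, when $h=a$, the hypothesis
on the area cannot be omitted, even if $4\pi$ is replaced by a smaller
constant.

\begin{proposition}\label{propEx}
For every $\delta>0$, there is a compact annulus $\Sigma\subset\mathbb{H}^3$
with $|H|=1$ and $\Length(\partial\Sigma)^2<\delta\Area(\Sigma)$.
\end{proposition}

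\begin{proof}
Write the metric as $d\rho^2+\cosh^2\!\rho\,dz^2+\sinh^2\!\rho\,d\theta^2$, and
consider a surface of revolution whose profile curve, parameterized by arc
length $\ell$, satisfies $\rho'=\sin\psi$ and $z'\cosh\rho=\cos\psi$. Its
principal curvatures are $\coth\rho\cos\psi$ and $\tanh\rho\cos\psi-\psi'$, so
its scalar mean curvature $H$ satisfies
$(\sinh\rho\cosh\rho\cos\psi)'=H\,(\sinh^2\!\rho)'$.

Fix $c\in(0,\frac12)$, let $b=\sqrt{1-2c}$, and take the profile curve with
$$\sinh\rho=\sqrt{b^2\ell^2+c^2/b^2},\qquad z'>0 .$$
A direct computation gives $\sinh\rho\cosh\rho\cos\psi=\sinh^2\!\rho+c$, and so
$H=1$. As $\ell_0\to\infty$, the annulus $\{|\ell|\leq\ell_0\}$ has boundary
length asymptotic to $4\pi b\,\ell_0$ and area asymptotic to
$2\pi b\,\ell_0^2$. Its isoperimetric ratio tends to $8\pi b$, which is less
than $\delta$ when $c$ is close to $\frac12$.
\end{proof}

\begin{remark}{\em
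The hypothesis on the area is used only to reach the range
$\lambda\geq\lambda_0$ in which~\eqref{positive} holds, and we do not claim
that $\pi/(2a^2)$ is the best threshold. The dimension of $N$ is used in an
essential way in Proposition~\ref{propGB}. In dimension four and higher, the
corresponding formula contains terms of higher degree in the curvature, and the
quadratic term has the unfavorable sign.}
\end{remark}

\section{Appendix.}

Both cases of equality were reduced to the following standard characterization
of round disks, whose short proof we include.

\begin{lemma}\label{lemmaDisk}
Let $\Sigma$ be a compact, connected Riemannian surface with nonempty boundary,
and let $k\geq0$ and $\lambda>0$. Suppose that $u\in C^2(\Sigma)$ satisfies
$|\nabla u|\leq1$ in $\Sigma$, $\ip{\nabla u,\nu}=1$ on $\partial\Sigma$ and
$$\Hess_\Sigma u=\kappa I,\qquad\text{where}\quad
\kappa=\sqrt{\lambda^2+k|\nabla u|^2}.$$
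Then $\Sigma$ is a round disk of curvature $-k$.
\end{lemma}

\begin{proof}
The equation shows that $u$ is smooth and that $\nabla\kappa=k\nabla u$. Hence
$$R(\xi,\zeta)\nabla u=k\big(\ip{\nabla u,\xi}\zeta-\ip{\nabla u,\zeta}\xi\big),$$
and the Gaussian curvature is $-k$ wherever $\nabla u\neq0$. The critical
points of $u$ are nondegenerate minima, so they are finite in number and the
curvature is $-k$ everywhere.

On $\partial\Sigma$ we have $\nabla u=\nu$. The flow of $-\nabla u$ is
therefore defined for all positive times, and each orbit converges to a
critical point. The basins of the critical points are open and $\Sigma$ is
connected, so there is only one critical point $x_0$.

Since $\nabla_{\nabla u}\nabla u=\kappa\nabla u$, the nonconstant orbits are
the geodesics issuing from $x_0$. Along each of them $v=|\nabla u|$ solves
$v'=\sqrt{\lambda^2+kv^2}$ with $v(0)=0$. This solution is strictly increasing,
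and it reaches $1$ at a length $r_0$ that does not depend on the geodesic. As
$v\leq1$ on $\Sigma$ and $v=1$ on $\partial\Sigma$, every such geodesic meets
$\partial\Sigma$ exactly at length $r_0$. Thus $\exp_{x_0}$ is a bijection from
the closed disk of radius $r_0$ onto $\Sigma$. Since the curvature is the
constant $-k\leq0$, it identifies $\Sigma$ isometrically with a round disk of
that curvature.
\end{proof}

\end{document}
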